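\documentclass[10pt,onecolumn,a4paper]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\poly}{\operatorname{poly}}
\begin{document}

\title{Efficiently decodable insertion/deletion codes\\ with order-optimal redundancy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct codes that correct $t$ \emph{worst-case} insertions and deletions by adding $O(t+t\log_q(n/t))$ symbols to a message of length $n$ over an alphabet of size $q$. This is optimal up to an absolute constant factor for all $q\ge2$ and $1\le t\le n$. Encoding and decoding are deterministic and take time $\poly(n,q)$. In particular, we obtain binary codes of rate $1-O(\eps\log(1/\eps))$ that are efficiently decodable from an $\eps$ fraction of insertions and deletions. The best rate previously achieved by efficient binary codes was $1-O(\eps\log^2(1/\eps))$.
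\end{abstract}

\section{Introduction}

This paper concerns codes of rate close to 1 that can be decoded in polynomial time from \emph{worst-case} insertions and deletions. We determine how much redundancy such codes need, up to an absolute constant factor.

The first efficient binary codes with constant rate and a constant error fraction are due to Schulman and Zuckerman \cite{SZ}. Guruswami and Wang \cite{GW} brought the rate to $1-\tilde O(\sqrt\eps)$ for an $\eps$ fraction of deletions. Guruswami and Li \cite{GL} obtained the same rate against insertions and deletions together, with running time $N^{\poly(1/\eps)}$ at block length $N$. The benchmark for all such results is the following classical bound.

\begin{lemma}\label{lem:lower}
Suppose a code maps $n$ symbols to $n+r$ symbols over an alphabet of size $q$ and corrects $t$ insertions and deletions, where $1\le t\le n$. Then $r\ge\frac t3(1+\log_q(n/t))$.
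\end{lemma}
\begin{proof}
Codewords remain distinct when their first $t$ symbols are deleted, so $r\ge t$. Each codeword has at least $\binom{n+r+t}{t}(q-1)^t$ supersequences of length $n+r+t$ (see \cite{Lev01}), and these sets are disjoint. Hence $r\ge t\log_q(n/t)-t$. Add twice the first inequality to the second.
\end{proof}

For binary codes and an $\eps$ fraction of errors, the rate is therefore at most $1-\Omega(\eps\log(1/\eps))$. Levenshtein's greedy construction \cite{Lev66} attains this order, but it takes exponential time.

\subsection{Prior Results}

The following are the best efficient constructions known to us. Here $n$ is the message length and $t$ is the number of errors.

1) Binary codes with redundancy $O(t\log^2(n/t))$, and so with rate $1-O(\eps\log^2(1/\eps))$. These were found independently by Cheng, Jin, Li, and Wu \cite{CJLW} and by Haeupler \cite{Hae}. They superseded the rate in \cite{GL} and the rate $1-O(\sqrt{\eps\log(1/\eps)})$ of \cite{HSV}.

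2) Binary codes with redundancy $O(t\log n)$ \cite{CJLW}. This is of optimal order when $t\le n^{1-\Omega(1)}$, but says nothing when $t$ is linear in $n$.

3) For each fixed $t$, binary codes with redundancy $2t\log_2n+O_t(1)$ \cite{GSY}; see also \cite{BWHV,XC}. The exponent of the running time depends on $t$.

4) Codes of rate $1-\eps-\gamma$ for an $\eps$ fraction of errors, over alphabets of size exponential in $1/\gamma$ \cite{HS}.

Haeupler \cite{Hae} also gave a \emph{randomized} document exchange protocol with the optimal $O(t\log(n/t))$ bits. Its guarantee holds for errors chosen independently of its randomness, so it does not give codes for worst-case errors.

\subsection{Our Results and Techniques}

We match Lemma \ref{lem:lower} over the whole range of parameters.

\begin{theorem}\label{thm:main}
For all integers $q\ge2$ and $1\le t\le n$, there is a code over an alphabet of size $q$ that maps $n$ symbols to $n+O(t+t\log_q(n/t))$ symbols and is decodable from $t$ insertions and deletions. It is constructible, encodable, and decodable in deterministic time $\poly(n,q)$. All implied constants are absolute.
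\end{theorem}

\begin{corollary}\label{cor:rate}
For all $q\ge2$, $0<\eps\le\frac12$, and $N$, there is a code of block length $N$ over an alphabet of size $q$, with rate $1-O(\eps+\eps\log_q(1/\eps))$, that is constructible, encodable, and decodable from an $\eps$ fraction of insertions and deletions in time $\poly(N,q)$. In particular, the rate is $1-O(\eps\log(1/\eps))$ for $q=2$, and $1-O(\eps)$ for $q\ge1/\eps$.
\end{corollary}

\begin{remark*}
The constants in our proof are very large. We do not reach the leading constant of the greedy construction, and we do not improve item 3 for fixed $t$. Our encoder also adds a pseudorandom mask to the message, so the codes are not systematic. We leave open whether deterministic document exchange for \emph{arbitrary} strings is possible in polynomial time with $O(t\log(n/t))$ bits.
\end{remark*}

Consider binary codes and let $L\approx\log(n/t)$. The codes in item 1 refine a hierarchy of hashes, following \cite{IMS}. There are $L$ levels. Each one corrects $\Theta(t)$ scattered wrong hashes exactly, at a cost of $\Theta(tL)$ bits. We use exact correction only a constant number of times, and divide decoding into two phases.

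The first phase locates each block of length $2^{O(L)}$ in the received word. It also has about $L$ levels, but \emph{each level costs only $O(t)$ bits}. A block is given a signature in which one edit changes $O(1)$ bits. At each level the decoder learns these signatures only approximately, from parities arranged along an expander. This suffices to locate most of the blocks that were still lost. Going from one level to the next, the signatures sample the text twice as densely, to cope with more heavily damaged regions. At the same time the blocks get \emph{longer}, which makes the location errors inherited from earlier levels negligible. This phase is the main new ingredient.

The second phase recovers the blocks once they are located. It adapts the $O(t\log n)$ construction of \cite{CJLW}, which is the closest earlier work. From there we take the use of a mask to make substrings distinct, the reconciliation of content-defined split points (which appear earlier in \cite{BGZ}), the packing of short hashes into one symbol, and the protection of the redundancy by a code of constant rate. In \cite{CJLW} a split point needs a name of $\Theta(\log n)$ bits. After our first phase its name only has to be unique within a block, so $O(L)$ bits suffice.

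Several other tools are borrowed. Bounding monotone self-matchings comes from \cite{HS,CJLW}. Hashes of constant size appear in the randomized protocol of \cite{Hae}. Our signatures are a form of one-bit minwise hashing \cite{LK,LOZ}, and the parities are analyzed as in sparse recovery by hashing \cite{CCF,BGIKS}.

\section{Preliminaries}

Let $[n]=\{0,\dots,n-1\}$ and $\Sigma=\ZZ_q$. Logarithms without a base are binary. Strings are indexed from 0, and $v[i,j)$ is the substring of $v$ at positions $i,\dots,j-1$. Positions outside $v$ are read as 0. We write $\Delta$ for insertion/deletion distance and $d_H$ for Hamming distance. A \emph{sketch} of $x$ is a binary string computed from $x$ whose length depends only on the parameters. A \emph{median} of a list is an entry such that at least half of the entries are no larger and at least half are no smaller. A \emph{chain} is a sequence of pairs of integers that is strictly increasing in both coordinates.

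A \emph{$b$-burst} replaces a substring of length at most $b$ by a string of length at most $b$; either may be empty. Let $\Delta_b(u,w)$ be the least number of $b$-bursts that turn $u$ into $w$. This is a metric, and $\Delta_b\le\Delta$. Any two strings of length at most $R$ are at distance at most $\lceil R/b\rceil$, and
\begin{equation}\label{eq:slide}
\Delta_b\big(v[i,j),v[i',j')\big)\le2\lceil\rho/b\rceil\qquad\text{if }|i-i'|,|j-j'|\le\rho.
\end{equation}

A \emph{$b$-decomposition} of $(u,w)$ with $d$ \emph{gaps} is a pair of factorizations
\[
u=z_0\alpha_1z_1\cdots\alpha_dz_d,\qquad w=z_0\beta_1z_1\cdots\beta_dz_d,\qquad|\alpha_i|,|\beta_i|\le b.
\]
The $z_i$ are its \emph{common parts}. If an interval $[i,j)$ of $u$ (or $w$) lies in no common part, then $i<g'$ and $j>g$ for some gap occupying positions $[g,g')$ of that string.

Every pair has a $b$-decomposition with at most $3\Delta_b(u,w)$ gaps. Indeed, by induction, $d$ bursts leave at most $d$ gaps of unrestricted length, whose total length is at most $db$ in each string. Subdividing the long ones adds at most $2d$ gaps.

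We use three standard tools.
\begin{itemize}
\item For all $\mu$ and $k$, there is a binary code with $\mu$ message bits and length $O(\mu+k)$ that is encodable, and decodable from $k$ insertions and deletions, in polynomial time \cite{SZ}.
\item For every $N$ and $\beta>0$, there is an efficiently computable \emph{$\beta$-biased} distribution on $\{0,1\}^N$ with seed length $O(\log(N/\beta))$ \cite{NN,AGHP}. Under it, the expectation of a function $f$ is within $\beta\|f\|$ of the uniform expectation, where $\|f\|$ is the sum of the absolute values of the Fourier coefficients of $f$. This norm is submultiplicative and bounds $|f|$. The indicator of an event depending on $r$ bits has norm at most $2^{r/2}$.
\item Polynomials of constant degree give $O(1)$-wise independent hash functions from $\lambda$ bits to at most $\lambda$ bits, with keys of $O(\lambda)$ bits.
\end{itemize}

The next lemma is syndrome decoding of algebraic-geometry codes, which plays the same role in \cite{CJLW,Hae}. We include a proof because we need it for every length.

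\begin{lemma}\label{lem:hamming}
A vector of $N$ symbols of $\lambda$ bits has a sketch of $O(d(\lambda+\log(2+N/d)))$ bits from which it can be recovered, given any vector that differs from it in at most $d$ symbols. Both algorithms run in time $\poly(N,d,\lambda)$.
\end{lemma}
\begin{proof}
Let $\ell$ be the least power of two with $\ell\ge N/d+16$, and split each symbol into elements of $\FF_{\ell^2}$. It suffices to give $O(d)$ linear forms on $\FF_{\ell^2}^N$ from which any $z$ of weight at most $d$ can be recovered. If $d\le\ell$, then $N\le\ell^2$ and Reed--Solomon syndromes work. Otherwise let $g\in[d,2d)$ be a power of two, and write $g=\ell^i/h$ with $i\ge2$ and $h<\ell$ a power of two.

The $i$th field $F=\FF_{\ell^2}(x_1,\dots,x_i)$ of the Garcia--Stichtenoth tower \cite{GS} has genus at most $\ell^i$. It has $\ell^i(\ell-1)$ rational evaluation places, identified by the values of $x_1,\dots,x_i$, and a totally ramified place $P_\infty$. The automorphisms $x_i\mapsto x_i+c$, $c\in\FF_\ell$, act freely on the evaluation places and fix $P_\infty$. Generator matrices of the one-point codes at $P_\infty$ are computable in polynomial time \cite{SAKSD}.

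Let $E$ be the fixed field of a subgroup of order $h$. By the Hurwitz formula its genus is at most $\gamma=g+1$. The orbits give $g(\ell-1)\ge N$ rational places of $E$; pad $z$ to this length. Let $C_\mu$ be the one-point code of degree $\mu$ on $E$ at the place below $P_\infty$. For $\mu<g(\ell-1)$, its words are the words of degree $\mu h$ on $F$ that are constant on orbits, so a basis is computable. By Riemann--Roch, $\dim C_\mu\ge\mu+1-\gamma$ and $C_\mu^\perp$ has distance at least $\mu-2\gamma+2$.

Our forms are the inner products with a basis of $C_{2d+3\gamma}$, and we decode as in \cite{SV}. Find a nonzero $f\in C_{d+\gamma}$ with $\langle z,ff'\rangle=0$ for all $f'\in C_{d+2\gamma}$, where products are coordinatewise. One exists, since some nonzero $f\in C_{d+\gamma}$ vanishes on the support of $z$. For any solution, $zf\in C_{d+2\gamma}^\perp$ has weight at most $d$, so $zf=0$. Thus $z$ is supported on the at most $d+\gamma$ zeros of $f$. Since $C_{2d+3\gamma}^\perp$ has larger distance than this, linear algebra determines $z$.
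\end{proof}

\begin{lemma}\label{lem:chain}
Keys $\sigma_0,\dots,\sigma_{M-1}$ are to be chosen in order from nonempty sets. Whether a pair $(j,i)\in[M]\times[N]$ is \emph{bad} depends only on $\sigma_0,\dots,\sigma_j$. Suppose that, for every $(j,i)$ and all earlier keys, at most a $p$ fraction of the choices of $\sigma_j$ make $(j,i)$ bad. Then we can choose keys so that every chain of bad pairs has length at most $5\sqrt{pMN}$. The time is polynomial in $M$, $N$, the sizes of the key sets, the bit length of $p$, and the time to test a pair.
\end{lemma}
\begin{proof}
Give $(j,i)$ weight $2p$ until $\sigma_j$ is chosen. Afterwards give it weight 2 if it is bad and 0 otherwise. Let $\Psi$ be the sum over all chains of the product of their weights, which dynamic programming computes. A chain has at most one pair with first coordinate $j$, so a random $\sigma_j$ does not increase $\Psi$ in expectation. Choose each key to minimize $\Psi$. Initially
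\[
\Psi=\sum_r\binom Mr\binom Nr(2p)^r\le\sum_r\frac{(2pMN)^r}{r!^2}\le e^{2\sqrt{2pMN}}.
\]
At the end, a bad chain of length $r$ contributes $2^r$ to $\Psi$, so $r\le(2\sqrt2/\ln2)\sqrt{pMN}$.
\end{proof}

\section{High Rate}

Fix $n,t,q$ as in Theorem \ref{thm:main}, and let $L_0$ be a sufficiently large absolute constant. Set
\[
k=2t,\qquad L=\lceil\log(qn/t)\rceil+L_0,\qquad a=\lfloor\log q\rfloor,\qquad
W=\begin{cases}2^{55L}&\text{if }k\ge2^{55L},\\2^{56L}&\text{otherwise.}\end{cases}
\]
Let $B$ be the least power of two with $aB\ge7\log W$. Then $B=O(L)$ and $q^B=2^{O(L)}$. Let $n'=MW$ be the least multiple of $W$ with $n'\ge n$. In the second case for $W$ we have $n\le2^Lk<W$, so $M=1$. In the first case $n'\le n+k\le3n$. Hence $M\le k$ always, and
\begin{equation}\label{eq:many}
M>1\quad\Longrightarrow\quad W=2^{55L}\le k\ \text{ and }\ n'\le2^Lk.
\end{equation}
From now on, \emph{efficient} means deterministic time $(n2^L)^{O(1)}=\poly(n,q)$. In particular, we can search through all keys of $O(L)$ bits.

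\subsection{The code}

A \emph{gram} is a substring of length $B$, and its position is that of its first symbol. A string is \emph{repeat-free} if its grams at different positions are different. The \emph{blocks} of $x\in\Sigma^{n'}$ are $x_J=x[JW,(J+1)W)$ for $J\in[M]$. A gram of $x$ is \emph{inner} if it lies within a block. Call $x$ \emph{generic} if
\begin{itemize}
\item[(G1)] every block is repeat-free, and
\item[(G2)] every chain of pairs $(i,i')$, where $i\ne i'$ are positions of equal inner grams, has length at most $k/W$.
\end{itemize}

\begin{lemma}\label{lem:mask}
Given any string in $\Sigma^{n'}$, we can efficiently find a mask, described by $O(kL)$ bits, whose sum with the string is generic.
\end{lemma}
\begin{proof}
Each block has its own seed of $O(L)$ bits. The seed generates $aW$ bits with bias $2^{-2aB}$, which we read as $W$ symbols in $[2^a]$ and add to the block.

Under a uniform mask, two given grams of the block agree with probability at most $2^{-aB}$. To see this, expose the mask from left to right: each symbol of the later gram must equal a symbol already exposed. The same bound holds for a given gram being equal to a fixed string. These events depend on at most $2aB$ bits, so under the biased mask each has probability at most $2^{1-aB}\le2W^{-7}$.

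Thus at least half of the seeds make the block repeat-free. Allow only those, which gives (G1). Call $(J,J')$ bad if $J'<J$ and the masked blocks $x_J$, $x_{J'}$ share a gram. This happens for at most a $4W^{-5}$ fraction of the allowed seeds of block $J$. By Lemma \ref{lem:chain}, we can make all bad chains have length at most $10MW^{-5/2}$.

Consider a chain as in (G2). By (G1), the two positions in each pair lie in different blocks. Among the pairs with $i>i'$, taking every $W$th one gives a bad chain of blocks, so there are at most $10MW^{-3/2}$ of them. The same holds for $i<i'$. The total is at most $20MW^{-3/2}\le k/W$.
\end{proof}

The two phases of the decoder are given by the following theorems, proved in Sections \ref{sec:align} and \ref{sec:recover}. All the algorithms in them are efficient.

\begin{theorem}\label{thm:align}
Every generic $x$ has a sketch of $O(kL)$ bits from which, given any $y$ with $\Delta(x,y)\le k$, we can compute strings $w_J\in\Sigma^W$ with $\sum_J\Delta_B(x_J,w_J)\le2^{28}k$.
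\end{theorem}

\begin{theorem}\label{thm:recover}
Fix a constant $C\ge1$. Every $x$ satisfying (G1) has a sketch of $O(kL)$ bits from which we can recover $x$, given any strings $w_J\in\Sigma^W$ with $\sum_J\Delta_B(x_J,w_J)\le Ck$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Encode as follows.

1) Pad the message with zeros to length $n'$, and add a mask from Lemma \ref{lem:mask} to get a generic $x$.

2) Concatenate the description of the mask with the sketches from Theorems \ref{thm:align} and \ref{thm:recover}, taking $C=2^{28}$. This gives $O(kL)$ bits.

3) Split these bits into $a$ parts of equal length, padding if needed. Encode each part with the code of \cite{SZ} for $k$ errors. Stack the $a$ binary codewords into one string $z$ over $[2^a]\subseteq\Sigma$.

4) Output $x[0,n)\circ z$.

The redundancy is $|z|=O(kL/a+k)=O(t+t\log_q(n/t))$.

To decode, cut the received word after $n$ symbols. The cut is within $t$ symbols of the true boundary, so the two parts are within distance $2t=k$ of $x[0,n)$ and $z$. In the second part, read any symbol outside $[2^a]$ as 0. Each of its $a$ binary layers is then within distance $k$ of the corresponding codeword, so we recover the mask and both sketches. The mask determines $x[n,n')$. Appending this to the first part gives $y$ with $\Delta(x,y)\le k$. Theorems \ref{thm:align} and \ref{thm:recover} recover $x$, and we subtract the mask.
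\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rate}]
We may assume $t=\lfloor\eps N\rfloor\ge1$. Apply Theorem \ref{thm:main} for $2t$ errors with $n=N-\lceil C't(1+\log_q(N/t))\rceil$, where $C'$ is a large constant. (If $n<2t$, the claimed bound on the rate is vacuous.) Pad the codewords with zeros to length $N$. The decoder discards as many final symbols as were added, which causes at most $t$ further errors.
\end{proof}

\subsection{Anchors}

Both phases sample positions of a string according to its local content. Fix a set $Z\subseteq\Sigma^B$ and a \emph{spacing} $b\ge B$. Position $i$ is an \emph{anchor} of $v$ if its \emph{neighborhood} $[i-b,i+2b)$ lies within $v$ and, among the grams at positions $i'$ with $|i'-i|<b$, exactly the one at $i$ belongs to $Z$. That gram is the \emph{label} of the anchor. Distinct anchors are at least $b$ apart.

Given a $b$-decomposition of $(u,w)$, call an anchor \emph{clean} if its neighborhood lies in a common part.

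\begin{lemma}\label{lem:stable}
The decomposition matches the clean anchors of $u$ bijectively with those of $w$, preserving labels. If there are $d$ gaps, each string has at most $4d$ anchors that are not clean.
\end{lemma}
\begin{proof}
The neighborhood of a position determines whether it is an anchor, and its label. An anchor $i$ that is not clean satisfies $g-2b<i<g'+b\le g+2b$ for some gap $[g,g')$. This range holds at most four anchors.
\end{proof}

Lemma \ref{lem:stable} holds for all strings, including those produced by the adversary. We need anchors to be plentiful only in the transmitted string.

\begin{lemma}\label{lem:dense}
Let $b$ and $G$ be powers of two with $B\le b\le2^L$ and $G\ge\max(b,L)^7$. Let $u$ be repeat-free, with length at most $W$ and divisible by $Gb$. We can efficiently find a set $Z$, described by $O(L)$ bits, such that every interval $[jGb,(j+1)Gb)$ of $u$ contains at least $G/64$ anchors of spacing $b$.
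\end{lemma}
\begin{proof}
Assign $\log(4b)$ bits to each element of $\Sigma^B$, and let $Z$ consist of the elements whose bits are all zero. Let $X_i$ indicate that the gram at position $i$ is in $Z$, so $\|X_i\|=1$. Split an interval into $g=G/4$ cells of length $4b$. Numbering the positions of a cell from 0, put
\[
Y=\sum_{b\le i<2b}X_i\Big(1-\sum_{0<|i'-i|<b}X_{i'}\Big).
\]
The cell contains at least $Y$ anchors. If the bits are uniform, the $X_i$ are independent with mean $1/(4b)$, because $u$ is repeat-free. So $\EE Y\ge1/8$, and different cells are independent. Also $\|Y-\EE Y\|\le2b^2$.

Let $S$ be the sum of $Y-\EE Y$ over the cells, with $\EE Y$ always denoting the uniform mean. Put $\Lambda=\max(b,L)$ and $\kappa=2\lceil\log(4W)/\log\Lambda\rceil$. Since $L_0$ is large, $\kappa\le\Lambda$. In the expansion of $\EE S^\kappa$ under uniform bits, only terms in which no cell occurs exactly once survive. There are at most $\binom g{\kappa/2}(\kappa/2)^\kappa\le(2g\kappa)^{\kappa/2}$ of them, each at most $(2b^2)^\kappa$. Moreover $\|S^\kappa\|\le(2b^2g)^\kappa$. So for $\beta$-biased bits, Markov's inequality gives
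\[
\Pr[S\le-g/16]\le\Big(\frac{2^{11}\kappa b^4}{g}\Big)^{\kappa/2}+\beta(32b^2)^\kappa\le\Lambda^{-\kappa/2}+\beta\Lambda^{3\kappa}.
\]
We have $4W\le\Lambda^{\kappa/2}\le4W\Lambda$. With $\beta=(4W\Lambda)^{-7}=2^{-O(L)}$, the probability is at most $1/(2W)$. By a union bound, some seed of $O(L)$ bits gives every interval at least $g/8-g/16=G/64$ anchors. We find it by exhaustive search.
\end{proof}

\section{Aligning the Blocks}\label{sec:align}

This section proves Theorem \ref{thm:align}. If $M=1$, take $w_0=y[0,W)$. Otherwise \eqref{eq:many} holds, which we now assume. With hindsight, fix the constants
\[
\delta=2^{-12},\qquad\eta=2^{-18},\qquad\theta=2^{-23},\qquad A=2^{26},\qquad K=2^{30}.
\]
There are levels $r=0,\dots,\tau$, where $\tau=L-\log B$. Level $r$ has parameters
\[
b=2^{L-r},\qquad R=W/K^{\tau-r},\qquad m=R/b,\qquad s=Ak/m.
\]
Its \emph{tiles} are the strings $u_j=x[jR,(j+1)R)$ for $j\in[M']$, where $M'=n'/R$. Each tile lies in a block and so is repeat-free. At the last level, $b=B$ and the tiles are the blocks. Passing to the next level merges $K$ tiles into one and divides $s$ by $2K$. At every level,
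\begin{equation}\label{eq:level}
R\ge2^{25L},\qquad 2^{24L}\mid m,\qquad m\le k,\qquad M'\le2^{-24L}k,\qquad M'\le2^Ls.
\end{equation}

\subsection{Signatures}

Each tile receives a function $h_j$ whose value on the tile is insensitive to a few edits, yet differs from its value on most other parts of $x$. Call $(j,i)$, where $0\le i\le n'-R$, a \emph{false match} if
\[
|i-jR|\ge R\qquad\text{and}\qquad d_H\big(h_j(u_j),h_j(x[i,i+R))\big)\le4\delta m.
\]

\begin{lemma}\label{lem:sig}
At each level, we can efficiently find efficiently computable functions $h_j:\Sigma^*\to\FF_2^m$, each described by $O(L)$ bits, with the following properties.
\begin{itemize}
\item[(a)] $d_H(h_j(v),h_j(v'))\le8\Delta_b(v,v')$ for all strings $v,v'$.
\item[(b)] A chain of false matches in which $i$ increases by at least $R/3$ at each step has length at most $4k/m$.
\end{itemize}
\end{lemma}
\begin{proof}
Use Lemma \ref{lem:dense} with $G=m$ to choose $Z_j$ so that $u_j$ has at least $m/64$ anchors of spacing $b$. Their labels are distinct. From a pairwise independent family, choose $g_j:\Sigma^B\to[m]$ taking at least $m/128$ values on these labels. Such a function exists, because each of $m/64$ fixed labels collides with another of them with probability at most $1/64$.

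For a string $v$ and $c\in[m]$, consider the labels of the anchors of $v$ with respect to $Z_j$. Let $F_{j,c}(v)$ be the least label that $g_j$ maps to $c$, or $\bot$ if there is none. Define
\[
h_j(v)_c=\chi_j(c,F_{j,c}(v)),
\]
where $\chi_j$ is a function to $\FF_2$ from an 8-wise independent family, chosen below.

By Lemma \ref{lem:stable}, one $b$-burst adds or removes at most eight labels. Each affects one coordinate of $h_j$. This proves (a).

Call $(j,i)$ \emph{related} if some inner gram of $x$ lying in $[i,i+R)$ also occurs in $u_j$. In a chain as in (b), take every third related pair. The windows $[i,i+R)$ of these pairs are disjoint, and each is disjoint from its own tile. The shared grams therefore form a chain as in (G2). So there are at most $3k/W\le3k/m$ related pairs.

Suppose $(j,i)$ is not related. The window crosses at most one block boundary, so its grams that are not inner occupy fewer than $B\le b$ consecutive positions. Hence at most one of its anchors has a label occurring in $u_j$. Thus $F_{j,c}(u_j)\ne F_{j,c}(x[i,i+R))$ for $m'\ge m/128-1\ge m/256$ values of $c$. For a random $\chi_j$, the differences of the two signatures in these coordinates are 4-wise independent uniform bits. Since $4\delta m\le m'/4$, the fourth moment bound shows that $(j,i)$ is a false match with probability at most
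\[
\frac{3m'^2/16}{(m'/4)^4}=\frac{48}{m'^2}\le\frac{2^{22}}{m^2}.
\]
Apply Lemma \ref{lem:chain} to the keys $\chi_j$, with the unrelated false matches as the bad pairs. All their chains then have length at most
\[
5\sqrt{2^{22}m^{-2}M'n'}=\frac{5\cdot2^{11}n'}{m\sqrt R}\le\frac km,
\]
by \eqref{eq:many} and \eqref{eq:level}. Adding the two bounds proves (b).
\end{proof}

\subsection{Recovering the signatures approximately}

The signatures of a level form an $M'\times m$ matrix. The decoder will hold an estimate of it in which a few rows are useless and the other rows contain scattered errors. Correcting those errors exactly would cost $\Theta(L)$ bits each. The next lemma spends only $O(sm)=O(k)$ bits in total.

\begin{lemma}\label{lem:approx}
A matrix $H\in\FF_2^{M'\times m}$ has a sketch of $O(sm)$ bits with the following property. Suppose $\hat H$ differs from $H$ in at most $\eta sm$ entries outside some unknown set $S$ of at most $s$ rows. From $\hat H$ and the sketch we can efficiently compute $\tilde H$ such that at most $s/32$ of its rows differ from the corresponding rows of $H$ in more than $\delta m$ entries.
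\end{lemma}
\begin{proof}
Let $V=\ZZ_\nu^2$ with $\nu=\lceil\sqrt{8s/\eta}\,\rceil$. The Margulis--Gabber--Galil graph on $V$ is given by eight explicit permutations, and its nontrivial eigenvalues have absolute value at most $5\sqrt2$ \cite[Theorem 8.2]{HLW}. Its $4L$th power is given by $2^{12L}$ permutations $\pi_\omega$, which we index by the field $\FF$ of that size. Let $P$ be the average of their permutation matrices. As $(50/64)^3<1/2$, every $f:V\to\mathbb R$ satisfies
\[
\|Pf\|_2^2\le\frac{(\sum_vf(v))^2}{|V|}+2^{-4L/3}\|f\|_2^2.
\]

Fix $\Omega\subseteq\FF$ of size $2^L$. By \eqref{eq:level}, we can give the rows distinct names $(v,\omega)\in V\times\Omega$. We can also assign a pair $(\alpha,\beta)\in\FF^2$ to each column so that all pairs are used equally often. In that column, put the entry of row $(v,\omega)$ in the \emph{bucket} $\pi_{\alpha\omega+\beta}(v)\in V$. The sketch lists the parity of every bucket of every column, which takes $|V|m=O(sm)$ bits. Define each entry of $\tilde H$ as the parity of its bucket minus the sum of the \emph{other} entries of $\hat H$ in that bucket.

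Let $U$ be a set of at most $2s$ rows, and let $f_\omega$ be the indicator of $\{v:(v,\omega)\in U\}$. Rows with the same $\omega$ never share a bucket. For $\omega\ne\omega'$, the indices $\alpha\omega+\beta$ and $\alpha\omega'+\beta$ of a random column are independent and uniform. So the average number, per column, of ordered pairs of distinct rows of $U$ sharing a bucket is
\begin{equation}\label{eq:coll}
\sum_{\omega\ne\omega'}\langle Pf_\omega,Pf_{\omega'}\rangle\le\Big\|P\sum_\omega f_\omega\Big\|_2^2\le\frac{|U|^2}{|V|}+2^{-4L/3}2^L|U|\le\eta s.
\end{equation}

Suppose the conclusion fails. Choose a set $T$ of $\lfloor s/32\rfloor+1\le s$ rows of $\tilde H$, each with more than $\delta m$ wrong entries, and let $U=S\cup T$. By \eqref{eq:coll}, at most $\eta sm$ of the wrong entries in these rows share a bucket with another row of $U$. Every other one shares its bucket with an error of $\hat H$ outside $U$, and no such error is counted twice. So there are at most $\eta sm$ of these as well. Hence $\delta m|T|\le2\eta sm$, that is, $|T|\le s/32$. This is a contradiction.
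\end{proof}

\subsection{The alignment algorithm}

\begin{proof}[Proof of Theorem \ref{thm:align}]
For each level $r<\tau$, the sketch contains the descriptions of the $h_j$, and the sketch from Lemma \ref{lem:approx} of the matrix $H$ with rows $H_j=h_j(u_j)$. This is $O(LM'+sm)=O(k)$ bits per level, and $O(kL)$ bits in all.

The decoder keeps an estimate $p_j$ of where each tile starts in $y$. At level 0 it sets $p_j=jR$. For $r=0,\dots,\tau-1$ it does the following.

\smallskip
1) Form $\hat H$ with rows $h_j(y[p_j,p_j+R))$, and compute $\tilde H$ by Lemma \ref{lem:approx}.

\smallskip
2) Consider the pairs $(j,p)$ with $0\le p\le|y|$ and $d_H(\tilde H_j,h_j(y[p,p+R)))\le2\delta m$. Find a longest chain of such pairs in which $p$ increases by at least $R/2$ at each step.

\smallskip
3) For each $(j,p)$ in this chain with $|p-p_j|>4R$, replace $p_j$ by $p$.

\smallskip
4) For each tile $J$ of the next level, take as its estimate a median of the $K$ numbers $p_{JK+i}-iR$, $i\in[K]$.

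\smallskip
At level $\tau$ it outputs $w_J=y[p_J,p_J+W)$.

\smallskip
\textsc{Correctness.}
Represent the edits by a monotone lattice path from $(0,0)$ to $(n',|y|)$. Its diagonal steps match equal symbols of $x$ and $y$, and it has at most $k$ other steps, which we call \emph{edits}. Continue the path diagonally beyond its end, matching zeros. At a given level, let $(jR,p_j^*)$ be the first point of the path with first coordinate $jR$. Let $e_j$ be the number of edits between this point and the corresponding point for $j+1$. Then $\sum_je_j\le k$ and
\begin{equation}\label{eq:true}
\Delta\big(u_j,y[p_j^*,p_j^*+R)\big)\le2e_j.
\end{equation}
Define the location error of a tile and its capped, rescaled version by
\[
\xi_j=|p_j-p_j^*|,\qquad\phi_j=\min\Big(1,\frac{\xi_j}{\theta R}\Big).
\]
We show by induction that, at the start of every level,
\begin{equation}\label{eq:inv}
\sum_j\phi_j\le s.
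\end{equation}
At level 0 this holds because $M'\le2^Lk/R=k/m$. Assume it at a level $r<\tau$.

\smallskip
\emph{Step 1 estimates most signatures well.}
The set $S=\{j:\phi_j=1\}$ has at most $s$ elements. For $j\notin S$ we have $\xi_j/b=\theta m\phi_j$, so \eqref{eq:slide} and \eqref{eq:true} give
\begin{equation}\label{eq:near}
\Delta_b\big(u_j,y[p_j,p_j+R)\big)\le2e_j+2+2\theta m\phi_j.
\end{equation}
By Lemma \ref{lem:sig}(a), the number of errors of $\hat H$ outside $S$ is at most
\[
16(k+M'+\theta ms)\le(32/A+16\theta)sm\le\eta sm.
\]
So Lemma \ref{lem:approx} applies. Call tile $j$ \emph{misread} if $d_H(\tilde H_j,H_j)>\delta m$. At most $s/32$ tiles are misread.

\smallskip
\emph{Step 2 locates most tiles.}
Call tile $j$ \emph{heavy} if $e_j>\delta m/16$. At most $2^{16}k/m$ tiles are heavy. If $j$ is neither heavy nor misread, then $(j,p_j^*)$ passes the test in Step 2, by \eqref{eq:true} and Lemma \ref{lem:sig}(a). Also $p_{j+1}^*\ge p_j^*+R-e_j\ge p_j^*+R/2$. These pairs thus form an admissible chain, so the decoder's chain omits at most $s/32+2^{16}k/m$ tiles.

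For a pair $(j,p)$ of the decoder's chain, let $(i,p)$ be the first point of the path with second coordinate $p$. Let $e'$ be the number of edits from this point to the first point with second coordinate $p+R$. As in \eqref{eq:true}, $\Delta(x[i,i+R),y[p,p+R))\le2e'$. We discard four kinds of pairs in turn.
\begin{itemize}
\item Pairs for which $j$ is misread, or $j$ or $j-1$ is heavy. There are at most $s/32+2^{17}k/m$.
\item Pairs with $e'>\delta m/16$. Each edit is counted by at most two pairs, so there are at most $2^{17}k/m$. Along the remaining pairs, $i$ increases by at least $R/2-\delta m/16\ge R/3$ at each step.
\item Pairs with $i>n'-R$. Since $i\le n'$, there are at most three.
\item Pairs with $|i-jR|\ge R$. For these, $d_H(H_j,h_j(x[i,i+R)))\le\delta m+2\delta m+16e'\le4\delta m$, so $(j,i)$ is a false match. By Lemma \ref{lem:sig}(b) there are at most $4k/m$.
\end{itemize}
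Every remaining pair has $|i-jR|<R$, and so $|p-p_j^*|\le R+e_{j-1}+e_j\le2R$, where $e_{-1}=0$. Call the tiles of these pairs \emph{located}. Since $k/m\ge1$, the number of tiles that are not located is at most
\[
s/16+2^{19}k/m\le s/8.
\]

\smallskip
\emph{Steps 3 and 4 restore the invariant.}
Let $\xi_j'$ be the error after Step 3. For a located tile, $\xi_j'\le\min(\xi_j,6R)$. Indeed, if $p_j$ is replaced then $\xi_j>2R\ge\xi_j'$, and if it is kept then $\xi'_j=\xi_j\le6R$. Put $\psi_j=\min(1,\xi_j'/(\theta KR))$. Treating $\phi_j<1$ and $\phi_j=1$ separately, we see that a located tile has $\psi_j\le6\phi_j/(\theta K)$. Hence
\[
\sum_j\psi_j\le\frac s8+\frac{6s}{\theta K}\le\frac{3s}{16}.
\]

Consider a tile $J$ of the next level. Write $E_J=\sum_{i\in[K]}e_{JK+i}$, and let $\xi_J^+$ and $\phi_J^+$ be its error and capped error. Its true start is $p^*_{JK}$, and each $p_{JK+i}^*-iR$ is within $E_J$ of this. At least half of the $K$ numbers in Step 4 are at least as far from $p_{JK}^*$ as their median is. So $\xi_J^+\le\xi'_{JK+i}+E_J$ for at least $K/2$ values of $i$. It follows that
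\[
\phi_J^+\le\frac2K\sum_{i\in[K]}\psi_{JK+i}+\frac{E_J}{\theta KR}.
\]
Sum over $J$ and use $k/(\theta R)\le s/(\theta A)=s/8$ to obtain
\[
\sum_J\phi_J^+\le\frac1K\Big(\frac{3s}8+\frac s8\Big)=\frac s{2K}.
\]
This is \eqref{eq:inv} for the next level.

\smallskip
At level $\tau$ we have $b=B$ and $R=W$. If $\phi_J<1$, we bound $\Delta_B(x_J,w_J)$ by \eqref{eq:near}. If $\phi_J=1$, we bound it by $W/B=m$. In both cases it is at most $2e_J+2+2m\phi_J$. By \eqref{eq:inv}, the sum is at most $4k+2Ak\le2^{28}k$.

\smallskip
\textsc{Runtime.} There are at most $L$ levels. Step 2 is a dynamic program over $M'(|y|+1)$ pairs, and the other steps are efficient by Lemmas \ref{lem:sig} and \ref{lem:approx}.
\end{proof}

\section{Recovering the Blocks}\label{sec:recover}

This section proves Theorem \ref{thm:recover}. Let $T$ be the least power of two with $T\ge\sqrt L$, and put $G=T^{16}$ and $D=GB$. Since $L_0$ is large, $G\ge L^8\ge\max(B,L)^7$, and $D=L^{O(1)}$ divides $W$. The \emph{segments} of $x$ are the strings $x[jD,(j+1)D)$. We first pass from blocks to segments, and then recover the segments. Every use of Lemma \ref{lem:hamming} below has $d=\Theta(k)$, $N\le k2^{O(L)}$, and $\lambda=O(L)$, and so costs $O(kL)$ bits.

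\subsection{From blocks to segments}

\begin{lemma}\label{lem:segments}
Under the hypotheses of Theorem \ref{thm:recover}, a sketch of $O(kL)$ bits lets us efficiently compute a string $v\in\Sigma^D$ for each segment $u$, so that the distances $\Delta_B(u,v)$ sum to $O(k)$.
\end{lemma}
\begin{proof}
For each block, use Lemma \ref{lem:dense} to choose $Z_J$ so that each of its segments contains at least $G/64$ anchors of spacing $B$. The sketch includes these sets, at a cost of $O(ML)$ bits. Anchors of both $x_J$ and $w_J$ are taken with respect to $Z_J$.

Suppose a string has anchors $i_1<i_2<\cdots$ with labels $a_1,a_2,\dots$, and put $i_0=0$ and $a_0=\bot$. Its \emph{links} are the triples $(a_{l-1},a_l,i_l-i_{l-1})$. Under one $B$-burst, a link is preserved unless it ends at an anchor that is not clean, or at the first clean anchor after the burst. By Lemma \ref{lem:stable}, the set of links changes by at most ten elements.

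Form the indicator vector of all pairs consisting of an index $J$ and a link of $x_J$. It has length at most $M(q^B+1)^2W\le k2^{O(L)}$. It differs from the corresponding vector for the $w_J$ in at most $10Ck$ places. We include its sketch from Lemma \ref{lem:hamming}, so the decoder learns the links of every block. The labels in a block are distinct. Following the links from $\bot$ thus gives the position and label of each of its anchors.

Each anchor $i$ of $x_J$ now casts the \emph{vote} $i'-i$, where $i'$ is the first anchor of $w_J$ with the same label. If there is none, it votes 0. For the segment $u=x_J[l,l+D)$, let $\mu$ be a median of the votes of its anchors, and output $v=w_J[l+\mu,l+\mu+D)$.

For the analysis, fix a $B$-decomposition of $(x_J,w_J)$ with $d_J\le3\Delta_B(x_J,w_J)$ gaps. Call an anchor of $x_J$ \emph{honest} if it is clean and its label is not the label of an anchor of $w_J$ that is not clean. The clean anchors of $w_J$ have distinct labels, so an honest anchor votes for its actual displacement. By Lemma \ref{lem:stable}, at most $8d_J$ anchors are dishonest.

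If at least half of the anchors of a segment are dishonest, then it has at least $G/128$ dishonest anchors. We always have $\Delta_B(u,v)\le G$, so such segments contribute at most $1024d_J$ in total.

In any other segment, $\mu$ lies between two honest votes. Let $d$ be the number of gaps $[g,g')$ of $x_J$ for which $[g,g']$ meets $[l,l+D]$. Replace the part of each such gap that lies in $u$ by the whole corresponding gap of $w_J$. This uses at most $d$ bursts and turns $u$ into a substring $w_J[l_1,l_2)$. Every honest vote $\mu_0$ in the segment satisfies $|l_1-l-\mu_0|\le dB$ and $|l_2-l-D-\mu_0|\le dB$. The same then holds for $\mu$, and \eqref{eq:slide} gives $\Delta_B(u,v)\le3d$. Each gap is counted by at most two segments, so these segments contribute at most $6d_J$. Summing over $J$ finishes the proof.
\end{proof}

\subsection{Decoding the segments}

\begin{lemma}\label{lem:short}
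Fix a constant $C'\ge1$. Every $x\in\Sigma^{n'}$ has a sketch of $O(kL)$ bits from which we can efficiently recover $x$, given a string $v\in\Sigma^D$ for each segment $u$ such that the distances $\Delta_B(u,v)$ sum to at most $C'k$.
\end{lemma}
\begin{proof}
Write each symbol with $\lceil\log q\rceil$ bits, so that a string of length at most $D$ becomes a binary polynomial of degree less than $D\lceil\log q\rceil$. Its \emph{hash} at $\zeta\in\FF_{2^\lambda}$ is the value of this polynomial at $\zeta$. Choose the least $\lambda$ with $2^\lambda>D^4\lceil\log q\rceil$, so $\lambda=O(\log L)$. A string $u$ of length $D$ has at most $D^3$ pairs of distinct substrings of equal length. So some point gives different hashes to the two members of every such pair. Let $\zeta(u)$ be the first such point.

We include the sketch from Lemma \ref{lem:hamming} of the vector of points $\zeta(u)$, one for each segment. The points $\zeta(v)$ differ from these in at most $C'k$ places, so the decoder learns them all. From now on, a substring of $u$ or $v$ is hashed at $\zeta(u)$.

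For $0\le r\le16$, cut $x$ into consecutive \emph{$r$-pieces} of length $D/T^r$. We show that the decoder can compute a guess for $x$ that is wrong in at most $12C'k$ of the $r$-pieces. For $r=0$, the strings $v$ form such a guess. To pass from $r$ to $r+1$, we do the following.

\smallskip
1) Associate with each $r$-piece the list of hashes of its $T$ subpieces. This is one symbol of $T\lambda=O(L)$ bits. Include the sketch of the vector of these symbols for $12C'k$ errors. Using its current guess, the decoder learns the hashes of all $(r+1)$-pieces.

\smallskip
2) For each segment $u$, use dynamic programming to assign as many of its $(r+1)$-pieces as possible, in order, to disjoint substrings of $v$ with the same length and hash. Guess each assigned piece to be its substring, and guess the others arbitrarily.

\smallskip
Fix a $B$-decomposition of $(u,v)$ with $d\le3\Delta_B(u,v)$ gaps. Among any disjoint intervals of length at least $B$ in either string, at most $2d$ fail to lie in a common part. The pieces that lie in common parts give a valid assignment, so at most $2d$ pieces are unassigned. If an assigned substring of $v$ lies in a common part, then it is a substring of $u$, and it equals its piece by the choice of $\zeta(u)$. So at most $2d$ assigned pieces are wrong. In all, at most $12\Delta_B(u,v)$ pieces of $u$ are wrong, which proves the claim for $r+1$.

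The 16-pieces have length $B$, so each is a symbol of $O(L)$ bits. One more sketch, for $12C'k$ errors in these symbols, recovers $x$. We have used Lemma \ref{lem:hamming} eighteen times, for a total of $O(kL)$ bits.
\end{proof}

Theorem \ref{thm:recover} follows by applying Lemma \ref{lem:segments} and then Lemma \ref{lem:short}. This completes the proof of Theorem \ref{thm:main}.

\end{document}
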